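\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}{\mathcal{N}}
\newcommand{\rb}{\bar\rho}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\Ab}{\bar A}
\newcommand{\id}[1]{\mathfrak{#1}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
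\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Goldfeld's conjecture for Hilbert modular forms]
{Goldfeld's conjecture for Hilbert modular forms\\ which are irreducible modulo $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Goldfeld's conjecture, Hilbert modular forms, ternary theta series, Heegner points}
\subjclass[2020]{Primary: 11F67, 11F41, 11F37, 11G40}

\begin{abstract}
Consider a Hilbert newform of even weight and trivial character whose Galois
representation is absolutely irreducible modulo some prime above $2$.
Under mild local hypotheses we prove that $100\%$ of its quadratic twists with
root number $+1$ have nonzero central value and, in parallel weight $2$, that
$100\%$ of those with root number $-1$ have a simple central zero.
The proof works with the Fourier coefficients of ternary theta series, and uses
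neither Selmer groups nor Euler systems.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field, and let $g$ be a cuspidal Hilbert newform
over $F$ with trivial central character, weight $\mathbf 2+2\mathbf k$ and
arbitrary level. Throughout we assume the following.

\begin{enumerate}[label=\textbf{Hg.},ref={Hg},leftmargin=*]
\item\label{Hg} For some prime above $2$ of the Hecke field, the residual Galois
representation $\rb$ of $g$ is absolutely irreducible.
\end{enumerate}

For an elliptic curve this says that the $2$-division field has Galois group
$S_3$. We order the quadratic characters $\chi$ of $F$ by the norm of their
conductor, and we center $L$-functions at $s=1/2$. Goldfeld's conjecture
\cite{goldfeld}, in its density form, predicts that $L(s,g\otimes\chi)$ almost
always vanishes at the center to the least order allowed by its root number. Our
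main result, Theorem~\ref{thm:main}, says that for $r\in\{0,1\}$
\[
 \ord_{s=1/2}L(s,g\otimes\chi)=r
 \quad\text{for $100\%$ of the $\chi$ giving root number $(-1)^r$,}
\]
provided that the corresponding local hypothesis below holds.

\begin{enumerate}[label=\textbf{H\arabic*.},ref={H\arabic*},start=0,leftmargin=*]
\item\label{H0} Either $\mathbf k=\mathbf 0$, or $[F:\Q]$ is even, or $g$ is
square-integrable at some prime.
\item\label{H1} We have $\mathbf k=\mathbf 0$. Moreover, either $g$ is
square-integrable at some odd prime, or $[F:\Q]$ is odd and $g$ is a principal
series at some prime above $2$.
\end{enumerate}

Recall that $g$ is square-integrable at every prime occurring in the level with
odd exponent. Since \ref{H1} implies \ref{H0}, under \ref{H1} half of the twists
have analytic rank $0$ and half have analytic rank $1$
(Corollary~\ref{coro:goldfeld}).

Sirolli and Tornar\'ia \cite{st2,st3} express the values $L(1/2,g\otimes\chi)$
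through the Fourier coefficients of generalized ternary theta series, and show
that these series are nonzero. Our theorem implies that, under \ref{Hg}, almost
all of the coefficients occurring in the formula of \cite{st2} are nonzero
(Corollary~\ref{coro:theta}).

For a general $g$, Waldspurger \cite{w91} and Friedberg--Hoffstein \cite{fh} give
infinitely many twists of minimal order. Over $\Q$ there are lower bounds such as
$X^{1-\epsilon}$ and $X/\log X$ for the number of these with conductor up to $X$
\cite{pp,os}. Positive proportions are known in special families (see \cite{kl})
and under the Riemann hypothesis \cite{hb}. For elliptic curves over $\Q$ the
conjecture has recently been obtained by combining Smith's theorem on
$2^\infty$-Selmer groups \cite{smith1,smith2} with the $2$-converse theorem
announced by OpenAI \cite{oa}; see also Burungale--Tian \cite{bt}. Here the base
field and the Hecke field are arbitrary, and so is the weight when $r=0$. We use
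no result from \cite{smith1,smith2,oa,bt}.

The proof goes as follows. Toric periods, and $2$-adic logarithms of Heegner
points, are the coefficients of a $2$-adic limit of ternary theta series. We
arrange $2^k$ twists in a cube, so that their coefficients form an element of the
group ring of $(\mathbb Z/2)^k$. Twisting the whole cube by one more prime
$\id q$, we find that this element is determined modulo $2$ by the trace of
$\Fr_{\id q}$ in a two-dimensional Galois representation. The Hecke relations in
half-integral weight force this representation to be a square root of $\rb$, and
then its image contains a large group of scalars. Multiplication by these scalars
makes the group ring element so random that none of its lifts to characteristic
zero can vanish on many vertices.

Several ideas come from earlier work. Multiplying by a theta function congruent
to $1$ modulo $2$ in order to reach Galois representations is due to Ono--Skinner
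\cite{os}, and is used in \cite{oa,bt}. Group ring congruences among twists appear
in \cite{kn,oa,bt}. Letting a last prime randomize a grid of twists is Smith's
strategy, and our cubes are sampled as in Host--Kra \cite{hk}. Bella\"iche
\cite{bellaiche} studies coefficients modulo $p$ through the image of a
pseudo-representation. Generating series of Heegner points go back to \cite{gkz},
and Kriz--Li \cite{kl} apply their $2$-adic logarithms to Goldfeld's conjecture.

In Sect.~\ref{sect:quat} we define the coefficients that we study, and in
Sect.~\ref{sect:central} we relate them to central values and derivatives.
Sect.~\ref{sect:cubes} attaches a Galois representation to a cube of twists, and
Sect.~\ref{sect:image} describes its image. Sect.~\ref{sect:aux} contains an
auxiliary result on group rings, and Sect.~\ref{sect:cheb} the form of the
Chebotarev theorem that we need. The main theorem is proved in
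Sect.~\ref{sect:main}. The Epilogue lists the cases which are left open.

\subsection*{Notation summary}

We write $\OO$ for the ring of integers of $F$, $F^+$ for its totally positive
elements and $\widehat F$ for its finite adeles. We use $\norm$ for absolute and
reduced norms. For $\xi\in F^\times$ we let $\chi^\xi$ be the character of
$F(\sqrt\xi)/F$. If $\Sigma$ is a finite set of primes, a subscript (resp.\
superscript) $\Sigma$ denotes components in (resp.\ outside) $\Sigma$. We let
$G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside
$\Sigma$ and infinity, and $C_\Sigma$ its maximal quotient of exponent $2$.
Ideals prime to $\Sigma$ have a \emph{class} in $C_\Sigma$.

We fix a large finite extension $\K/\Q_2$, with ring of integers $\oo$,
uniformizer $\varpi$ and residue field $\F$, and an isomorphism
$\overline\Q_2\simeq\mathbb C$ inducing the prime of Hypothesis~\ref{Hg}. The
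Hecke eigenvalues $a_{\id p}\in\oo$ of $g$ are normalized as the traces of a
representation with cyclotomic determinant \cite{taylor}. Thus $\rb$ takes values
in $\SL_2(\F)$, and $\tr\rb(\Fr_{\id p})\equiv a_{\id p}$. For a matrix $h$ over a
ring of characteristic $2$, we let $h^{(2)}$ be the matrix of the squares of its
entries.

\section{Quaternionic modular forms and theta series}\label{sect:quat}

Let $B$ be a totally definite quaternion algebra over $F$, with maximal order
$\OO_B$. Let $W\subseteq B$ be the space of elements of trace zero. Let $S$ be a
finite set of primes which generates the class group and contains the primes
dividing $2$, the different of $F$, the level of $g$ and the discriminant of $B$.
Fix $\xi_0\in F^+$ and $\omega_0\in W_S$ with $\norm(\omega_0)=\xi_0$, and a
compact open subgroup $H$ of the centralizer of $\omega_0$ in $B_S^\times$. Put
\[
 \mathcal X=\widehat B^\times/\widehat F^\times H\,\widehat\OO_B^{S,\times}.
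\]
A \emph{$2$-adic quaternionic form} is a continuous function
$\varphi:B^\times\backslash\mathcal X\to\oo$. We call it an \emph{eigenform} if,
for every $\id p\notin S$, summing $\varphi$ over neighbors in the tree at
$\id p$ multiplies it by $a_{\id p}$.

Consider pairs $(\xi,t)\in F^+\times\widehat F^\times$ with $(\xi t^2)_S=\xi_0$.
A \emph{special point} for $(\xi,t)$ is a $B^\times$-orbit of pairs
$(\omega,b)\in W\times\mathcal X$ such that $\norm(\omega)=\xi$ and
$t\,b^{-1}\omega b\in\{\omega_0\}\times\widehat\OO_B^S$. There are finitely many,
and their stabilizers in $B^\times/F^\times$ have bounded order. Given a character
$\varepsilon$ of $\{\pm1\}^S$, we let
\[
 \lambda(\xi,t)=\sum_{[\omega,b]}\frac{\varphi(b)}{|\mathrm{Stab}(\omega,b)|},
 \qquad
 \lambda^\varepsilon(\xi,t)=\sum_{u\in\{\pm1\}^S}\varepsilon(u)\lambda(\xi,ut).
\]
These vanish unless $\xi t^2$ is integral outside $S$, and
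\begin{equation}\label{eqn:sign}
 \lambda^\varepsilon(\xi\eta^2,t\eta^{-1}u)=\varepsilon(u_S)\,\lambda^\varepsilon(\xi,t)
 \qquad(\eta\in F^\times,\ u\in\widehat\OO^\times,\ u_S^2=1).
\end{equation}

We say that $(\xi,t)$ \emph{represents} the ideal $\id d$ generated by
$(\xi t^2)^S$. If $(\xi',t')$ represents the same ideal, then
$F(\sqrt{\xi/\xi'})$ is unramified everywhere and split at $S$, so it equals $F$.
Hence the two pairs differ as in \eqref{eqn:sign}, and
$\lambda^\varepsilon(\id d)$ is defined up to sign. Let $\mathcal D$ be the set of
square-free ideals which are represented. Then
$\id d\mapsto\chi_{\id d}=\chi^{-\xi}$ is a bijection from $\mathcal D$ onto the
set of quadratic characters which agree with $\chi^{-\xi_0}$ at $S$ and at
infinity. Outside $S$ the conductor of $\chi_{\id d}$ is $\id d$.

Let $\mathcal J$ be the set of integral ideals prime to $S$ with trivial class in
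$C_S$. Each $\id n\in\mathcal J$ is generated by $\nu s^2$ for a pair
$(\nu,s)\in F^+\times\widehat F^\times$ with $(\nu s^2)_S=1$, unique in the same
sense. We say that this pair represents $\id n$. Then $(\xi\nu,ts)$ represents
$\id{dn}$.

\begin{prop}\label{prop:hecke}
Let $\varphi$ be an eigenform, let $(\xi,t)$ represent an integral ideal $\id d$,
and let $\pi$ be a uniformizer at $\id p\notin S$. Put $e=\chi^{-\xi}(\id p)$ if
$\id p\nmid\id d$, and $e=0$ otherwise. Then
\[
 \lambda^\varepsilon(\xi,t\pi)+e\,\lambda^\varepsilon(\xi,t)
 +\norm(\id p)\,\lambda^\varepsilon(\xi,t/\pi)=a_{\id p}\,\lambda^\varepsilon(\xi,t).
\]
\end{prop}

\begin{proof}
This is Eichler's commutation relation. Fix $\omega$. For $n\geq0$ let $f_n$ be
the characteristic function of the set of vertices of the tree whose maximal
order contains the order of conductor $\id p^n$ of $F_{\id p}[\omega]$, and let
$f_{-1}=0$. For $n=0$ this set is a vertex, an edge or an apartment, according as
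$\id p$ is inert, ramified or split. In general it is the $n$-neighborhood of that
set. Hence the adjacency operator sends $f_n$ to
$f_{n+1}+ef_n+\norm(\id p)f_{n-1}$, where $n=\lfloor v_{\id p}(\id d)/2\rfloor$.
\end{proof}

Let $\mathcal U=\prod_{\id p\in S}(1+4\id p\OO_{\id p})$. We extend
$\lambda^\varepsilon$ to the pairs with $(\xi t^2)_S\in\xi_0\,\mathcal U^2$ by
invariance under $t\mapsto t\,\mathcal U$, and by zero to all other pairs in
$F\times\widehat F^\times$. By Chevalley's theorem \cite{chevalley} we can fix an
ideal $\id m$ such that every unit congruent to $1$ modulo $\id m$ is the square
of a unit lying in $\mathcal U$.

Let $\Sigma\supseteq S$ be finite. A Hecke eigenform $\Pi$ of parallel weight $2$,
cuspidal or Eisenstein, with level supported on $\Sigma$, has eigenvalues
$a_\Pi(\id n)$. It also has a two-dimensional $2$-adic representation of
$G_\Sigma$ with traces $a_\Pi(\id p)$, whose determinant we denote by $d_\Pi$. Let
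$\mathcal V_\Sigma$ be the $\overline\Q_2$-span of the functions
\[
 (\id n,\id a)\longmapsto a_\Pi(\id n)/d_\Pi(\id a),
\]
where $\id n$ is integral, $\id a$ is fractional, and both are prime to $\Sigma$.
On these functions the operators
\begin{equation}\label{eqn:operators}
 (T_{\id p}f)(\id n,\id a)=f(\id{pn},\id a)+f(\id n/\id p,\id a/\id p),
 \qquad (S_{\id p}f)(\id n,\id a)=f(\id n,\id a/\id p)
\end{equation}
have eigenvalues $a_\Pi(\id p)$ and $d_\Pi(\id p)$. As usual, the term with
$\id n/\id p$ is omitted if $\id p\nmid\id n$.

\begin{prop}\label{prop:theta}
Let $\varphi$ be any locally constant form, and let $(\xi,t)$ represent an
integral ideal $\id d$. Assume that $\Sigma$ contains the primes dividing
$\id{md}$, and let $\id M=4\prod_{\id p\in\Sigma}\id p$. Let $(\nu_0,s_0)$
represent an ideal $\id n_0\in\mathcal J$ prime to $\Sigma$. Let $\id M'$ be a
sufficiently divisible modulus supported on $\Sigma$. If
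$\id n=\nu\id n_0\id a^2$ with $\nu\in F^+$ and $\nu\equiv1\bmod\id M'$, put
\[
 f(\id n,\id a)=\frac{\chi^\xi(\id a)}{\norm(\id a)}
 \sum_{w\in F,\ s_0aw\in\id M\widehat\OO}
 \lambda^\varepsilon\big(\xi(\nu_0\nu-w^2),\,ts_0a\big),
\]
where the idele $a$ generates $\id a$ and $a_\Sigma=1$. Put $f(\id n,\id a)=0$
otherwise. Then $f$ is well defined and belongs to $\mathcal V_\Sigma$.
\end{prop}

\begin{proof}
Choose a compact open $U_S\subseteq B_S^\times$ which fixes $\varphi$ and meets
the centralizer of $\omega_0$ in $H$. Let $\Phi_S$ be the sum over
$u\in\{\pm1\}^S$ of $\varepsilon(u)$ times the characteristic function of the
compact open set $u\,\mathcal U\cdot\mathrm{Ad}(U_S)\omega_0$. Let $\Phi$ be its
product with the characteristic function of $\widehat W^S\cap\widehat\OO_B^S$. For
every pair $(\xi',t')$ we have
\[
 \lambda^\varepsilon(\xi',t')=\sum_b\frac{\varphi(b)}{|\mathrm{Stab}(b)|}
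 \sum_{\norm(\omega)=\xi'}\Phi(t'b^{-1}\omega b),
\]
where $b$ runs through the finite class set of level
$U_S\widehat\OO_B^{S,\times}$.

The quadratic space $(W,\xi^{-1}\norm)\oplus(F,w^2)$ is totally positive, of
dimension $4$ and discriminant $\xi$. Take its theta series for the Schwartz
functions $\Phi(tb^{-1}\omega b)\mathbf 1_{\id M\widehat\OO}(w)$, and let
$\theta$ be their sum with the above weights. It is a holomorphic form of parallel
weight $2$ on $\SL_2$ over $F$, spherical outside $\Sigma$. By the formulas of the
Weil representation, its $\nu$-th Fourier coefficient at $\diag(s,s^{-1})$ is
\begin{equation}\label{eqn:fourier}
 \chi^\xi(s)\,|s|^2\sum_{sw\in\id M\widehat\OO}\lambda^\varepsilon(\xi(\nu-w^2),ts).
\end{equation}

Let $U\subseteq\GL_2(\widehat\OO)$ be a principal congruence subgroup, with level
supported on $\Sigma$ and divisible by $\id m$, such that $U\cap\SL_2$ fixes
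$\theta$. The finite adelic matrices $\diag(\eta,\eta^{-1})$ with
$\eta\in\OO^\times\cap\mathcal U$ also fix $\theta$, and every unit in $\det U$ is
the square of such an $\eta$. Hence $\theta$ extends to a function on
$\GL_2(F)\SL_2(\mathbb A_F)F_\infty^\times U$ which is invariant under $\GL_2(F)$
and $F_\infty^\times U$. Extending it by zero we get a Hilbert modular form of
parallel weight $2$ and level $U$, which we decompose into eigenforms $\Pi$.

Now \eqref{eqn:fourier} is, up to the archimedean factor $\norm(\nu)$, a sum of
values of Whittaker functions at $\diag(\nu s,s^{-1})$. Evaluate it at
$(\nu_0\nu,s_0a)$. If $\id M'$ is divisible by the level of $U$, the factors at
$\Sigma$ are constant. So each $\Pi$ contributes a constant times
$a_\Pi(\id n)/d_\Pi(\id a)\norm(\id a)$. Thus $f$ agrees with an element of
$\mathcal V_\Sigma$ whenever $\id n\id a^{-2}$ lies in the narrow ray class of
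$\id n_0$. Twisting the $\Pi$ shows that $\mathcal V_\Sigma$ is stable under
multiplication by ray class characters of $\id n\id a^{-2}$, which gives the
result.
\end{proof}

\section{Central values and special points}\label{sect:central}

In this section $S$ and $\xi_0$ are given, and we choose $B$, $\omega_0$, $H$ and
$\varphi$. Put $L_{\id d}(s)=L(s,g)L(s,g\otimes\chi_{\id d})$. Its root number is
the same for all $\id d\in\mathcal D$, say $(-1)^j$ with $j\in\{0,1\}$.

\begin{prop}\label{prop:central}
If $j=1$, assume that $\mathbf k=\mathbf 0$ and that $-\xi_0$ is not a square at
some prime $\id l\mid2$. Then there is an eigenform $\varphi$ such that, for every
$\id d\in\mathcal D$,
\[
 \ord_{s=1/2}L_{\id d}(s)=j
 \iff \lambda^\varepsilon(\id d)\neq0\text{ for some }\varepsilon.
\]
\end{prop}

\begin{proof}
We use the theorem of Tunnell--Saito and the formulas of Waldspurger and
Gross--Zagier; see \cite{w85} and \cite[Chapter~1]{yzz}. Let $K=F(\sqrt{-\xi})$.
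At each place there is exactly one quaternion algebra on which the local component
of $g$ has a nonzero functional invariant under the local torus given by $K$. It
does not depend on $\id d$, it is split outside $S$ and infinity, and it is
ramified at infinity. If $j=0$ these algebras come from a global one, and
otherwise they define a Shimura curve. The toric period, respectively the Heegner
point modulo torsion, of a pure tensor is nonzero if and only if $L_{\id d}$ has
order $j$ and no local functional kills the tensor. Outside $S$, the spherical
vector for a maximal order containing $\OO_K$ is not killed \cite{gp}.

If $(\xi,t)$ represents a square-free ideal, then $t\omega$ generates the maximal
order of $K$ outside $S$, and the special points form a single orbit of
$\widehat K^\times$. So $\lambda(\xi,t)$ is a nonzero multiple of
$\int\varphi(ab)\,da$, taken over
$K^\times\widehat F^\times\backslash\widehat K^\times$. It suffices to find
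$\varphi$ such that these integrals are nonzero exactly when $L_{\id d}$ has order
$j$.

Let $j=0$, and let $B$ be the global algebra. Realize the Jacquet--Langlands
transfer of $g$ in functions $\varphi_0:\widehat B^\times\to V$ with
$\varphi_0(\gamma b)=\gamma\varphi_0(b)$, where $V$ is the algebraic
representation over $\K$ given by the weight. Take a pure tensor $\varphi_0$,
spherical outside $S$, which at $S$ is not killed by the functionals for the
centralizer of $\omega_0$. Let $H$ fix $\varphi_0$. Let $\ell\neq0$ be a functional
on $V$ invariant under this centralizer at the primes above $2$. Put
$\varphi(b)=\ell(b_2^{-1}\varphi_0(b))$, scaled to be integral. This is an
eigenform. For a special point $(\omega,b)$ the functional
$\ell\circ(ab)_2^{-1}$ is independent of $a\in\widehat K^\times$ and is
$K^\times$-invariant. So the integral is the toric period of a test vector.

Let $j=1$. Let $\mathrm{Sh}$ be the Shimura curve, and let $\mathcal A$ be the
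quotient of its Jacobian attached to $g$. The Hecke field $E$ is totally real of
degree $\dim\mathcal A$, and it acts on $\mathcal A$ up to isogeny. Let $B$ be
obtained by changing the invariant at $\id l$. Since $K_{\id l}$ is a field, we
can choose $\omega_0$. By \cite{carayol,bz} (see also \cite[Chapter~8]{yzz}), the
supersingular part of $\mathrm{Sh}(\mathbb C_2)$ at $\id l$ and of level $U$ is
\[
 B^\times\backslash\mathcal M(\mathbb C_2)\times\widehat B^{\id l,\times}/U^{\id l},
\]
compatibly with Hecke operators. Here $\mathcal M$ is a Lubin--Tate or Drinfeld
space with level structure, on which $B_{\id l}^\times$ acts continuously. Fix a
point $z_0$ of the tower of these spaces with complex multiplication by
$F_{\id l}[\omega_0]$, and put $P(b)=[b_{\id l}z_0,b^{\id l}]$. For a special
point $(\omega,b)$, the points $P(ab)$ form the Galois orbit over $K$ of a point
with complex multiplication by $K$.

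Let $\varphi_0:\mathrm{Sh}\to\mathcal A$ be a modular parametrization which is a
pure tensor, chosen as before; at $\id l$ we use the torus determined by $z_0$.
Let $\log:\mathcal A(\mathbb C_2)\to\mathbb C_2$ be the component of the logarithm
on which $E$ acts through $E\subseteq\K$. It does not vanish at algebraic points
of infinite order (see \cite{bsw}). Indeed, otherwise the $2$-adic analytic
subgroup theorem \cite[Theorem~1]{matev} would give a nonzero abelian subvariety
with tangent space in the kernel of this component. Its translates under $E$ would
generate a proper $E$-stable abelian subvariety. This is impossible, because the
dimension of such a subvariety is divisible by $[E:\Q]$.

The Heegner points are defined over the fixed field $F_{\id l}(\sqrt{-\xi_0})$, so
we may assume that their logarithms lie in $\K$. Choose a continuous $\K$-linear
retraction $\mathrm{pr}:\mathbb C_2\to\K$. For $H$ small, a multiple of
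$\mathrm{pr}\circ\log\circ\,\varphi_0\circ P$ is an eigenform. Its integrals are
nonzero multiples of the logarithms of the Heegner points of test vectors, as
required.
\end{proof}

\section{Cubes of twists and Galois representations}\label{sect:cubes}

From now on $\varphi$ is an eigenform. Let $\mathcal P$ be the set of primes
$\id q\in\mathcal J$ with $a_{\id q}\in\oo^\times$. By Dickson's classification we
may assume that the image of $\rb$ is one of the following:
\begin{enumerate}[label=(\Roman*)]
\item a dihedral group of monomial matrices, of order $2n$ with $n>1$ odd;
\item $\SL_2(\F_0)$, for a subfield $\F_0\subseteq\F$ with $|\F_0|\geq4$.
\end{enumerate}
In both cases the commutator subgroup contains elements of nonzero trace, so
$\mathcal P$ has positive density.

Fix $\id y\in\mathcal D$, and let $\Sigma_0$ consist of $S$ and the primes
dividing $\id{my}$. Fix $\kappa\in C_{\Sigma_0}$ with trivial image in $C_S$.
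Assume that for some $\varepsilon$ the values $\lambda^\varepsilon(\id{yn})$, for
$\id n$ prime to $\Sigma_0$ and of class $\kappa$, are not all zero. They are
bounded. Let $c$ be a multiple of $\lambda^\varepsilon$ for which these values lie
in $\oo$ and one of them is a unit.

Let $\Omega_k$ be the group of functions on $\{0,1\}^k$ generated by the
$\gamma_i(x)=(-1)^{x_i}$. We view $A_k=\oo[\Omega_k]$ as a ring of functions on
$\{0,1\}^k$, and we let $\Ab_k=A_k/\varpi$. The elements
$\tau_J=\prod_{i\in J}(\gamma_i-1)$ form a basis of $A_k$, and the values of
$\tau_J$ are divisible by $2^{|J|}$. Moreover
\begin{equation}\label{eqn:groupring}
\begin{gathered}
 A_{k+1}=\{(a,a')\in A_k^2:a\equiv a'\bmod 2A_k\},\qquad
 2^k\oo^{\{0,1\}^k}\subseteq A_k,\\
 \Ab_k=\F[\tau_1,\dots,\tau_k]/(\tau_1^2,\dots,\tau_k^2).
\end{gathered}
\end{equation}

A \emph{cube} of dimension $k$ consists of $2k$ distinct primes
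$\id q_{i,0},\id q_{i,1}\in\mathcal P\smallsetminus\Sigma_0$ such that
$\id q_{i,0}$ and $\id q_{i,1}$ have the same class in $C_{\Sigma_0}$. Let
$\Sigma$ be the union of $\Sigma_0$ and these primes, and put
$\id q_x=\prod_i\id q_{i,x_i}$. Fix pairs representing $\id y$ and each
$\id q_{i,e}$, the latter with first entry $\nu_{i,e}$. Multiplying them we obtain
pairs $(\xi_x,t_x)$ representing $\id{yq}_x$. Define
$\bchi:G_\Sigma\to\Omega_k$ by
\[
 \bchi(\sigma)(x)=\prod_i\chi^{\nu_{i,0}\nu_{i,1}}(\sigma)^{x_i}.
\]
The inertia groups at the primes of the cube generate $\Omega_k$. Hence the image
of $(\rb,\bchi)$ is the product of the image of $\rb$ and $\Omega_k$.

An integral ideal $\id n$ prime to $\Sigma$ is \emph{permitted} if $\id q_x\id n$
has class $\kappa$. This does not depend on $x$, and we use the same word for
elements of $C_\Sigma$ and $G_\Sigma$. If $\id n$ is permitted and represented by
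$(\nu,s)$, we let
\[
 \bc(\id n)=\big(c(\xi_x\nu,t_xs)\big)_{x\in\{0,1\}^k}.
\]
By \eqref{eqn:sign} this is defined up to a sign common to all coordinates. For
other $\id n$ we let $\bc(\id n)=0$. The cube is \emph{integral} if
$\bc(\id n)\in A_k$ for all $\id n$. The cube of dimension $0$ is integral.

\begin{prop}\label{prop:galois}
Consider an integral cube such that some $\bc(\id n)$ is a unit. There exist a
finite local commutative $A_k/2$-algebra $R$ with residue field $\F$, an
$A_k$-linear map $\mu:R\to A_k/2$ and a representation
$\rho:G_\Sigma\to\GL_2(R)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\det\rho=\bchi$, and $R$ is generated over $A_k$ by the elements
$T_{\id p}=\tr\rho(\Fr_{\id p})$.
\item $T_{\id p}^2=a_{\id p}$ for every $\id p\notin\Sigma$.
\item $\bc(\id n)\equiv\mu(T_{\id n})\bmod2A_k$ for every $\id n$ prime to
$\Sigma$, where $T_{\id n}$ is given by the usual Hecke recursions.
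\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline{\mathcal V}$ be the module of reductions modulo $2A_k$ of those
$A_k$-valued functions whose coordinates lie in $\mathcal V_\Sigma$. We claim that
it contains
\[
 h(\id n,\id a)=\bchi(\id a)\,\bc(\id n).
\]
Fix a permitted $\id n_0$. Approximate $\varphi$ uniformly by a locally constant
form, so closely that $c$ does not change modulo $2^{k+1}$. Apply
Proposition~\ref{prop:theta} to each $(\xi_x,t_x)$, with a common $\id M'$, and
scale as in the definition of $c$. This gives a vector valued function
$\mathbf f$. The vector $(\chi^{\xi_x}(\id a))_x$ equals $\pm\bchi(\id a)$. Every
nonzero term in the sum over $w$ corresponds to an ideal prime to $\Sigma$ with
the same class in $C_\Sigma$ as $\id n_0$, so it lies in $A_k$. The terms for $w$
and $-w$ are equal. Therefore $\mathbf f$ takes values in $A_k$, and modulo $2A_k$
it is the restriction of $h$ to the set where $\id n\id a^{-2}$ is in the ray
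class of $\id n_0$.

The narrow ray class group modulo squares is $C_\Sigma$. Let $\id b^2$ run through
the squares of that group. Then
$\sum_{\id b}\bchi(\id b)\mathbf f(\id n,\id{ab})$ reduces to the restriction of
$h$ to the class of $\id n_0$ in $C_\Sigma$. Summing over the permitted classes
proves the claim.

The operators \eqref{eqn:operators} preserve $\overline{\mathcal V}$. Let $R$ be
the $A_k$-algebra that they generate in the endomorphisms of the Hecke module
generated by $h$. Put $\mu(r)=(rh)(\OO,\OO)$. Then (c) holds, and
$S_{\id p}=\bchi(\id p)$ in $R$. Furthermore
\[
 (T_{\id p}^2h)(\id n,\OO)\equiv
 \bc(\id p^2\id n)+\mathbf 1_{\id p\nmid\id n}\,\bchi(\id p)\bc(\id n)+\bc(\id n/\id p^2)
 \equiv a_{\id p}\bc(\id n)
\]
by Proposition~\ref{prop:hecke}, because
$(\chi^{-\xi_x\nu}(\id p))_x=\pm\bchi(\id p)$. This proves (b), and shows that $R$
is local with residue field $\F$.

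Only finitely many eigenforms $\Pi$ were used. By the Chebotarev theorem, the
traces and determinants of their representations define a continuous
two-dimensional determinant with values in their Hecke algebra over $\oo$, and
hence one with values in $R$. By (b) it is residually that of the representation
$\rho_0$ with $\rho_0^{(2)}=\rb$, which is absolutely irreducible. So it comes
from a representation $\rho$ lifting $\rho_0$, by
\cite[Theorem~2.22]{chenevier}.
\end{proof}

By (b) and the Hecke recursions,
\begin{equation}\label{eqn:squarefree}
 T_{\id n}\in A_k\cdot\prod_{v_{\id p}(\id n)\text{ odd}}T_{\id p}.
\end{equation}
The next lemma shows, in particular, that the proposition applies to every
integral cube.

\begin{lemma}\label{lem:unit}
Given an integral cube, every permitted class in $C_\Sigma$ contains an ideal
$\id n$ such that $\bc(\id n)\in A_k^\times$.
\end{lemma}

\begin{proof}
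For $k=0$ this is our normalization. Let $k\geq1$, and apply
Proposition~\ref{prop:galois} to the cube of dimension $0$. By
\eqref{eqn:squarefree} there is a square-free $\id n_1$ of class $\kappa$ with
$\mu(T_{\id n_1})$ a unit. Let $M$ be the field cut out by $\rho$ and
$C_{\Sigma_0}$. Replace the primes $\id q_{1,0},\dots,\id q_{k,0}$ and the prime
factors of $\id n_1$ by distinct primes outside $\Sigma$ with the same Frobenius
classes in $M$, and let $\id n$ be their product. Since $M$ is unramified outside
$\Sigma_0$, we can give $\id n$ any permitted class in $C_\Sigma$. The coordinate
of $\bc(\id n)$ at $x=0$ is congruent to
$\mu(T_{\id n_1})\prod_ia_{\id q_{i,0}}$, which is a unit. As $A_k$ is local,
$\bc(\id n)$ is a unit.
\end{proof}

\begin{lemma}\label{lem:extend}
Consider an integral cube, and distinct primes
$\id q,\id q'\in\mathcal P\smallsetminus\Sigma$ with the same class in
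$C_{\Sigma_0}$ and with $T_{\id q}=T_{\id q'}$ in $R$. Then adjoining
$(\id q,\id q')$ gives an integral cube.
\end{lemma}

\begin{proof}
The new vectors are $(\pm\bc(\id{qn}),\pm\bc(\id q'\id n))$, with $\id n$ prime to
$\id{qq}'$. Both entries are congruent to $\mu(T_{\id q}T_{\id n})$, so
\eqref{eqn:groupring} applies.
\end{proof}

\section{The image of Galois}\label{sect:image}

Fix an integral cube. The matrices $h\in\SL_2(R)$ with $h^{(2)}=1$ form a
Heisenberg group $\mathcal H$. Its elements are
\[
 h=z\,n(\beta,\gamma),\qquad n(\beta,\gamma)=\smat{1&\beta\\ \gamma&1+\beta\gamma},
 \qquad z^2=1,\quad \beta^2=\gamma^2=0,
\]
and they multiply by the rule
\begin{equation}\label{eqn:heis}
 n(\beta,\gamma)\,n(\beta',\gamma')=(1+\beta\gamma')\,n(\beta+\beta',\gamma+\gamma').
\end{equation}
Thus $v(h)=(\beta,\gamma)$ is a homomorphism with central kernel, and $\mathcal H$
has exponent dividing $4$. A direct computation shows that conjugation by
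$s\in\SL_2(R)$ multiplies the column vector $v$ by $s^{(2)}$. For $u\in\Omega_k$,
conjugation by $\delta(u)=\diag(1,u)$ multiplies it by $u$.

Let $L_0$ be the field cut out by $\rb$, and $L$ the field cut out by
$(\rb,\bchi)$. By Kummer theory, the Galois group of the maximal pro-$2$ extension
of $L_0$ unramified outside $\Sigma$ and infinity has $O(|\Sigma|)$ generators. By
Schreier's formula, the same holds for its subgroups of bounded index.

\begin{lemma}\label{lem:size}
We have $|\rho(G_\Sigma)|\leq\exp(O_k(|\Sigma|^2))$.
\end{lemma}

\begin{proof}
The square of any element of $R$ lies in the image of $\oo$. So the common kernel
of $\rho^{(2)}$ and $\bchi$ cuts out a Galois $2$-extension of $L_0$ of degree
$O_k(1)$. Its image under $\rho$ lies in $\mathcal H$. It therefore has class at
most $2$, exponent dividing $4$ and $O_k(|\Sigma|)$ generators.
\end{proof}

In the rest of this section and in the next one, we replace $R$, $\mu$ and $\rho$
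by their reductions modulo $\varpi$. Then $R$ is an $\Ab_k$-algebra and
$\rho^{(2)}=\rb$. Let
\[
 \Gamma=\rho(G_L)\subseteq\mathcal H,\qquad Z=[\Gamma,\Gamma]\subseteq R^\times.
\]
Given a family $(e_i)$ in $R$, write $e_I=\prod_{i\in I}e_i$. We call $I$
\emph{admissible} if $|I|$ is even or if we are in case (II).

\begin{prop}\label{prop:image}
There is a finite family $(e_i)_{i\in\mathcal E_0\sqcup\mathcal E_1}$ of elements
of square zero in $R$, with $|\mathcal E_1|\leq2[L_0:F]$, satisfying the following.
\begin{enumerate}[label=(\alph*)]
\item $1+e_ie_j\in Z$ for $i,j\in\mathcal E_0$. Every element of $Z$ is $1$ plus
an $\F$-linear combination of the $e_I$ with $|I|$ even and positive.
\item If $|J|\geq2$ then $1+\tau_Je_ie_j\in Z$ for all $i,j$. In case (II), also
$1+\tau_Je_i\in Z$.
\item If $\sigma\in G_\Sigma$ is permitted and $\tr\rb(\sigma)\neq0$, then
$\mu(\tr\rho(\sigma)\,e_I)$ is a unit for some admissible $I$.
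\end{enumerate}
\end{prop}

\begin{proof}
Since $\rho^{(2)}=\rho_0^{(2)}$ and $\det\rho=\bchi$, we can write
\[
 \rho(\sigma)=z(\sigma)\,n(v(\sigma))\,\delta(\bchi(\sigma))\,\rho_0(\sigma),
 \qquad z(\sigma)^2=1.
\]
Choose $\sigma_0\in\ker\bchi$ such that $\rho(\sigma_0)$ has odd order and
$\rho_0(\sigma_0)$ generates the diagonal subgroup of the image of $\rho_0$. After
conjugation, $\rho(\sigma_0)=\rho_0(\sigma_0)$. In case (II) choose also
$\sigma_1\in\ker\bchi$ with $\rho_0(\sigma_1)=\smat{1&1\\0&1}$. Conjugating by a
diagonal matrix, we make the two entries of the first row of $\rho(\sigma_1)$
equal. Then the first coordinate of $v(\sigma_1)$ is $0$.

Let $\id v=v(\Gamma)\subseteq R^2$. An element $\sigma$ acts on it by
$\bchi(\sigma)\rb(\sigma)$. So $\id v$ is stable under $\Omega_k$ and under the
$\F_2$-algebra spanned by the image of $\rb$. This algebra is
$\mathrm{End}_{\F_0}(V_0)$, where $\F_0$ is the trace field and $V_0$ is an
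$\F_0$-form of $\F^2$. After scaling, $V_0$ has a basis $u_1,u_2$ of determinant
$1$, which in case (II) we take to be the standard one. Hence
$\id v=\id eu_1+\id eu_2$ for an $\F_0[\Omega_k]$-module $\id e\subseteq R$ of
elements of square zero. Let $\mathcal E_0$ index the elements of $\id e$. By
\eqref{eqn:heis}, elements of $\Gamma$ above $eu_1$ and $e'u_2$ have commutator
$1+ee'$, and (a) follows.

Suppose that $\rho_0(\sigma)$ is monomial. Then
$\sigma\sigma_0\sigma^{-1}\sigma_0^{\mp1}\in G_L$ for a suitable sign, and its
image in $\id v$ is $(1+\rb(\sigma_0)^{\pm1})v(\sigma)$. This operator is
invertible and preserves $\id v$, so $v(\sigma)\in\id v$. In case (I) this applies
to every $\sigma$. We take $\mathcal E_1=\varnothing$, and (b) follows from (a).

In case (II) it applies to $\sigma\in\ker\rb$, and shows that every $\delta(u)$
lies in $R^\times\rho(\ker\rb)$. So for $\sigma\in\ker\bchi$, the commutator of
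$\delta(\gamma_i)$ and $\rho(\sigma)$ lies in $\Gamma$. Its image in $\id v$ is
$\tau_i(v(\sigma)+w)$, where $w\in\F_0^2$ consists of the off-diagonal entries of
$\rho_0(\sigma)\smat{0&0\\0&1}\rho_0(\sigma)^{-1}$. For $\sigma=\sigma_1$ we have
$w=(1,0)$, whence $\tau_i\in\id e$. It follows that $\tau_iv(\sigma)\in\id v$ for
all $\sigma\in\ker\bchi$. Let $\mathcal E_1$ index the coordinates of $v(\sigma)$,
for $\sigma$ in a set of representatives of $\Gal(L_0/F)$ in $\ker\bchi$. Then
$\tau_ie\in\id e$ whenever $e$ is $1$ or a member of the family. Together with (a)
this gives (b).

To prove (c), let $R^+$ be the $\Ab_k$-span of the $e_I$ with $I$ admissible. In
case (II) let $\mathcal G=\GL_2(R^+)$. In case (I) let $R^-$ be the span of the
other $e_I$, and let $\mathcal G$ be the group of invertible matrices with one
diagonal in $R^+$ and the other in $R^-$. We have shown that each $\rho(\sigma)$
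lies in $\mathcal G$ up to a scalar of square $1$. The scalars in $\mathcal G$ are
the units of $R^+$. So the class of this scalar in $R^\times/R^{+\times}$ is a
homomorphism which factors through $C_\Sigma$. In case (I), which of the two
diagonals lies in $R^+$ is also decided by the class in $C_\Sigma$. Let $\sigma$
be as in (c), so that $\tr\rho(\sigma)$ is a unit. By \eqref{eqn:squarefree} we
get $T_{\id n}\in\tr\rho(\sigma)\,R^+$ for every $\id n$ in the class of $\sigma$.
Now (c) follows from Lemma~\ref{lem:unit}.
\end{proof}

\section{An auxiliary result}\label{sect:aux}

We say that $f\in\Ab_k$ is \emph{$\epsilon$-degenerate} if it has a lift to $A_k$
which vanishes on at least $\epsilon2^k$ points of $\{0,1\}^k$. Let
$\id b_k\subseteq\Ab_k$ be the $\F_2$-span of the $\tau_J$ with $|J|\geq2$. Random
elements of finite sets are taken uniformly and independently, and dimensions are
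over $\F$.

\begin{lemma}\label{lem:rank}
For each $\eta\in(0,1)$ there is $\eta'\in(0,\eta)$ such that the following holds
for every integer $C\geq1$ and every $k$ large in terms of $\eta$ and $C$. Let $Q$
be a quotient ring of $\Ab_k$, and let $a,b\in\Ab_k$ with $\dim aQ\geq\eta2^k$.
Then a random $\beta\in\id b_k$ satisfies $\dim(b+\beta a)Q\geq\eta'2^k$, except
with probability at most $2^{-k^C}$.
\end{lemma}

\begin{proof}
Choose an integer $h$ with $2^{-h}\leq\eta/4$, and put $\eta'=\eta/(8h)$. Let
$j=C+1$, and choose $n$ with $(1-2^{-j})^n\leq\eta/4$. Split $\{1,\dots,k\}$ into
$n$ nearly equal parts. Let $U_i$ be the $\F_2$-span of the $\tau_J$ with $|J|=j$
and $J$ in the $i$-th part. Then $\log|U_i|\gg k^{C+1}$.

Suppose that the $\beta$ violating the bound have density greater than $2^{-k^C}$.
The same then holds in some coset of $\bigoplus U_i$. By $n$ applications of the
Cauchy--Schwarz inequality, a proportion at least $2^{-2^nk^C}$ of the boxes
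$\prod_i\{\beta_i,\beta_i'\}$ in this coset consist of such elements. For $k$
large, one of these boxes has all $u_i=\beta_i-\beta_i'$ nonzero. Put $M=aQ$. Rank
is subadditive, so
\begin{equation}\label{eqn:smallrank}
 \operatorname{rank}\Big(\sum y_iu_i\text{ on }M\Big)<2\eta'2^k
 \qquad\forall\,y\in\{0,1\}^n.
\end{equation}
Let $r$ be the rank of this operator when the $y_i$ are indeterminates. A nonzero
minor of size $r$ is a polynomial of degree $r$. By the Schwartz--Zippel lemma
with multiplicities \cite{dkss}, its average order of vanishing on $\{0,1\}^n$ is
at most $r/2$. So the rank is at least $r/2$ at some point of $\{0,1\}^n$. To
contradict \eqref{eqn:smallrank} it suffices to prove that $r\geq\eta2^k/(2h)$.

Write $M=\Ab_k/\id I$, and give $\tau_l$ the weight $2^l$. The initial monomial of
an element is its monomial of least weight. Let $\Delta$ be the set of $J$ such
that $\tau_J$ is not initial for any element of $\id I$. It is closed under taking
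subsets, and it indexes a basis of $M$. Let $\tau_{J_i}$ be initial for $u_i$.
Reduction modulo $\id I$ only raises weights. Rescale the basis and the $y_i$ by
powers of a parameter according to their weights, and specialize the parameter to
$0$. This shows that $r$ is at least the rank of the $\Delta\times\Delta$ matrix
whose row $J$ has the entry $y_i$ in the column $J\smallsetminus J_i$ for each
$J_i\subseteq J$, and zeros elsewhere. Now let $y_i$ be the $i$-th power of a
parameter, and keep the lowest term of each row. We find that $r$ is at least the
number of distinct sets $J\smallsetminus J_{i(J)}$, where $J\in\Delta$ and $i(J)$
is the first index with $J_i\subseteq J$.

The $J_i$ are disjoint. For a random subset $J$ of $\{1,\dots,k\}$, the index
$i(J)$ fails to exist with probability at most $\eta/4$. Each $J_i$ is as likely
to be disjoint from $J$ as to be contained in it. So, with probability at least
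$1-2^{-h}$, fewer than $h$ of the $J_i$ with $i<i(J)$ are disjoint from $J$. At
least $\eta2^k/2$ members of $\Delta$ avoid both exceptions, and on these the map
$J\mapsto J\smallsetminus J_{i(J)}$ is at most $h$ to one. The bound on $r$
follows.
\end{proof}

\begin{lemma}\label{lem:multi}
Given $\epsilon\in(0,1)$ and $\ell\geq0$, there is $K\geq1$ with the following
property. Let $f(\beta_1,\dots,\beta_n)$, with $n\leq\ell$, be a polynomial over
$\Ab_K$ of degree at most one in each variable, in which the coefficient of
$\beta_1\cdots\beta_n$ is a unit. Then for random $\beta_i\in\id b_K$, its value
is $\epsilon$-degenerate with probability at most $\epsilon/2$.
\end{lemma}

\begin{proof}
Put $\eta_0=\epsilon/2$ and $\eta_{i+1}=\eta_i'$, and choose an integer
$N>2/(\epsilon\eta_\ell)$. For $Y\subseteq\{0,1\}^k$ let $A_Y$ be the ring of
restrictions to $Y$ of elements of $A_k$. It is free of rank $|Y|$ over $\oo$. Put
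$Q_Y=A_Y/\varpi$.

Call $Y$ an \emph{$m$-level set} if $Y=\{x:w(x)\equiv0\bmod2^m\}$ for some
$w\in A_k$. Only the coefficients of the $\tau_J$ with $|J|<m$ matter here. So for
$k$ large there are at most $2^{k^{m+1}}$ such sets.

For $k\leq K$ consider the projection $\Ab_K\to\Ab_k$ killing the $\tau_i$ with
$i>k$. It maps $\id b_K$ onto $\id b_k$. Let $f_i$ be the coefficient of
$\beta_{i+1}\cdots\beta_n$ in $f$, a polynomial in $\beta_1,\dots,\beta_i$. Then
$f_0$ is a unit, $f_n=f$, and $f_i=b_i+\beta_if_{i-1}$ with $b_i$ independent of
$\beta_i$. Apply Lemma~\ref{lem:rank} $n$ times with $C=m+2$, and take a union
bound over $Y$. If $k$ is large in terms of $m$, $\ell$ and $\epsilon$, then except
with probability $\epsilon/(2N)$ we have
\begin{equation}\label{eqn:level}
 \dim fQ_Y\geq\eta_\ell2^k
 \quad\text{for every $m$-level set $Y$ with }|Y|\geq\eta_02^k.
\end{equation}
Put $m_1=1$. Choose such a $k_s\geq m_s$ for $m_s$, and put $m_{s+1}=k_s+1$. Let
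$K=k_N$. With probability at least $1-\epsilon/2$, condition \eqref{eqn:level}
holds for all $N$ pairs $(m_s,k_s)$. We show that $f$ is then not
$\epsilon$-degenerate.

Suppose that a lift of $f$ vanishes on a proportion $\epsilon$ of $\{0,1\}^K$. Fix
$(m,k)=(m_s,k_s)$, and cut $\{0,1\}^K$ into faces by fixing the last $K-k$
coordinates. On at least a proportion $\epsilon/2$ of the faces, the lift has at
least $\eta_02^k$ zeros. Its restriction $w\in A_k$ to such a face lifts the
projection of $f$. Let $Y$ be its $m$-level set, and let
\[
 Y'=\{x\in Y:w(x)\not\equiv0\bmod2^{k+1}\}.
\]
By \eqref{eqn:groupring}, $w$ is congruent modulo $2A_k$ to a function vanishing
on $Y\smallsetminus Y'$. That function acts on $A_Y$ with rank at most $|Y'|$.
Hence $|Y'|\geq\dim fQ_Y\geq\eta_\ell2^k$.

So for each $s$, the lift has $2$-adic valuation in $[m_s,m_{s+1})$ on a
proportion at least $\epsilon\eta_\ell/2$ of $\{0,1\}^K$. These $N$ sets are
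disjoint, which contradicts the choice of $N$.
\end{proof}

\begin{prop}\label{prop:random}
Given $\epsilon\in(0,1)$ there is $K\geq1$, depending only on $\epsilon$, $\oo$
and $\rb$, with the following property. Consider an integral cube of dimension
$K$, and a permitted $\sigma\in G_\Sigma$ with $\tr\rb(\sigma)\neq0$. Then
$\mu(z\tr\rho(\sigma))$ is $\epsilon$-degenerate for a proportion at most
$\epsilon$ of the $z\in Z$.
\end{prop}

\begin{proof}
Put $\mu_I(z)=\mu(z\tr\rho(\sigma)\,e_I)$. By Proposition~\ref{prop:image}(c)
there is a maximal admissible set $I_0\sqcup I_1$, with
$I_0\subseteq\mathcal E_0$ and $I_1\subseteq\mathcal E_1$, such that
$\mu_{I_0\sqcup I_1}(1)$ is a unit. By maximality and part (a) of that
proposition, $\mu_{I_0\sqcup I_1}(z)$ is a unit for every $z\in Z$.

We first shrink $I_0$. Multiplying $z$ by
$\prod_{\{i,j\}\subseteq I_0}(1+y_{ij}e_ie_j)$, with random $y_{ij}\in\F_2$, does
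not change its distribution. Suppose that we have found $I\subseteq I_0$ with
$\mu_{I\sqcup I_1}$ a unit, and that the unexposed variables are the $y_{ij}$ with
$\{i,j\}\subseteq I$. Fix $i\in I$. For $j\in I\smallsetminus\{i\}$ we have
\[
 \mu_{(I\smallsetminus\{i,j\})\sqcup I_1}
 =y_{ij}\,\mu_{I\sqcup I_1}+(\text{a function of the exposed variables}),
\]
because the $e_l$ have square zero. So, except with probability $2^{1-|I|}$, one
of these is a unit. We remove the corresponding pair from $I$ and continue. Choose
$\ell_0$ with $2^{1-\ell_0}\leq\epsilon/2$. We conclude that for a proportion at
least $1-\epsilon/2$ of the $z$, there is an admissible $I$ with $\mu_I(z)$ a unit
and $|I|\leq\ell=\ell_0+2[L_0:F]$.

Let $Z'$ be the subgroup of elements of $Z$ congruent to $1$ modulo
$(\tau_1,\dots,\tau_K)$. If $\mu_I$ is a unit at $z$, it is a unit on $zZ'$.
Consider such a coset. Write $e_I=r_1\cdots r_n$, where each $r_i$ is a product of
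two members of the family, except that in case (II) the last one may be a single
member. By Proposition~\ref{prop:image}(b) we have $1+\beta r_i\in Z'$ for every
$\beta\in\id b_K$. For $z'\in zZ'$ the polynomial
\[
 \mu\Big(z'\tr\rho(\sigma)\prod_i(1+\beta_ir_i)\Big)
\]
has the unit $\mu_I(z')$ as top coefficient. Take $K$ as in
Lemma~\ref{lem:multi}. Then a proportion at most $\epsilon/2$ of the coset gives
$\epsilon$-degenerate values.
\end{proof}

\section{Equidistribution of Frobenius elements}\label{sect:cheb}

The degree of the field cut out by $\rho$ grows with the number of prime factors
of $\id y$, and its discriminant is too large for the effective Chebotarev
theorem. We get around this by observing that changing one prime factor of $\id y$
changes the relevant class functions only by functions of bounded degree.

Let $L$ be the field attached as in Sect.~\ref{sect:image} to $2K$ primes of
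$\mathcal P$. Fix $\sigma_1\in G_F$ with $\tr\rb(\sigma_1)\neq0$. A \emph{symbol}
is a class function $\Psi$ on $G_F$, equal to $\pm1$ on the conjugates of
$\sigma_1G_L$ and to $0$ elsewhere, which factors through a finite Galois
extension $M\supseteq L$ admitting a subgroup $Z_M\subseteq\Gal(M/L)$ such that:
\begin{itemize}
\item $Z_M$ is central in $\Gal(M/F)$, and both $Z_M$ and $\Gal(M/L)/Z_M$ are
killed by $2$;
\item $\sigma_1$ fixes no nontrivial element of $\Gal(M/L)/Z_M$;
\item $\Psi(z\sigma)=\psi(z)\Psi(\sigma)$ for a character $\psi$ of $Z_M$.
\end{itemize}
The \emph{form} of $\Psi$ is the alternating pairing $\psi([\,\cdot,\cdot\,])$ on
$G_L$. Taking composita we see that a product of symbols is a symbol, whose form
is the product of their forms.

\begin{lemma}\label{lem:symbol}
Let $M\supseteq L$ be the smallest Galois extension of $F$ through which a symbol
$\Psi$ factors, and let $r$ be the rank of its form. Then
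$[M:L]\leq2^r4^{[L:F]}$. If a prime is ramified in $M$ but not in $L$, then every
irreducible character occurring in $\Psi$ is ramified at that prime.
\end{lemma}

\begin{proof}
Start with any $M$ as in the definition. Let $N\subseteq\Gal(M/L)$ be normal in
$\Gal(M/F)$, with $\psi$ trivial on $N\cap Z_M$. Let $\sigma$ be in the support of
$\Psi$. It fixes no nontrivial element of $N/(N\cap Z_M)$, so every element of
$\sigma N$ is conjugate to one of $\sigma(N\cap Z_M)$. Hence $\Psi$ is invariant
under $N$.

So if the minimal $M$ differs from $L$, we have $Z_M=\{\pm1\}$ and $\psi(-1)=-1$,
and every nontrivial normal subgroup of $\Gal(M/F)$ inside $\Gal(M/L)$ contains
$-1$. This applies to the subgroup generated by the inertia groups above the given
prime, and gives the last assertion. The center of $\Gal(M/L)$ has index $2^r$ and
exponent dividing $4$. Extend $\psi$ to it. The extension has at most $[L:F]$
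conjugates, and their common kernel is trivial, which gives the bound.
\end{proof}

We use the following theorem of Lemke Oliver and Smith \cite[Sect.~1.2]{los}. Fix
$n$, let $\Delta$ be large and let $0<\delta<1$. Consider the nontrivial Galois
extensions of $F$ with degree at most $n$ and absolute discriminant at most
$\Delta$. All but $\Delta^{2\delta}(\log\Delta)^{O(1)}$ of them satisfy
\begin{equation}\label{eqn:los}
 \Big|\sum_{\norm\id q\leq Y}\phi(\Fr_{\id q})\Big|\leq Y\exp\big(-c_1\sqrt{\delta\log Y}\big)
 \qquad\forall\,Y\geq(\log\Delta)^{2+n/(2\delta)}
\end{equation}
for every faithful irreducible character $\phi$. Here $c_1>0$ and the implied
constant depend only on $F$ and $n$, and not on $\delta$.

From now on $X\to\infty$ and $\Lambda=\log\log X$.

\begin{prop}\label{prop:cheb}
Fix $K$ and $\alpha>0$, and let $\mathcal Y\subseteq[X^\alpha,X]$ have $O(\log X)$
elements. All but $o(X)$ square-free ideals $\id d$ with $\norm\id d\leq X$ have
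at most $2\Lambda$ prime factors and satisfy the following. Take any $2K$ primes
of $\mathcal P$ with norm at most $\exp(\Lambda^4)$. Let $\Psi$ be any symbol for
the corresponding $L$ which has nontrivial form and is unramified outside these
primes, $S$ and the divisors of $\id{md}$. Then
\begin{equation}\label{eqn:cheb}
 \Big|\sum_{\norm\id q\leq Y}\Psi(\Fr_{\id q})\Big|\leq Y\exp(-\Lambda^3)
 \qquad\forall\,Y\in\mathcal Y.
\end{equation}
\end{prop}

\begin{proof}
Implied constants may depend on $K$ and $\alpha$. Put $\theta=\exp(-\Lambda^3)$.
Call a prime \emph{large} if its norm exceeds $\exp(\Lambda^8)$. By the
Tur\'an--Kubilius inequality we may assume that $\id d$ has at most $2\Lambda$
prime factors, of which at most $(\log\Lambda)^2$ are not large.

Suppose first that the minimal field $M$ of $\Psi$ is unramified at the large
primes. As in Lemma~\ref{lem:size}, its degree is $\exp(O((\log\Lambda)^4))$. So
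both its degree and the logarithm of its discriminant are $(\log X)^{o(1)}$. The
effective Chebotarev theorem \cite{lo} applies to each conjugacy class, with error
$O(Y\exp(-(\log X)^{1/3}))$ besides the main term and a possible exceptional term.
By \cite{stark}, the latter comes from a character of $\Gal(M/F)$ of order at most
$2$. Since the form of $\Psi$ is nontrivial, $-1$ is a commutator. So $\Psi$ is
orthogonal to all one-dimensional characters, and \eqref{eqn:cheb} holds.

It remains to count the ideals $\id d=\id d_0\id p$, with $\id p$ large, for which
\eqref{eqn:cheb} fails for a symbol $\Psi_{\id p}$ ramified at $\id p$. There are
$O(X\exp(-\Lambda^8))$ choices of $\id d_0$. There are $\exp(O(\Lambda^4))$
choices of $Y$, of the $2K$ primes and of the coset $\sigma_1G_L$. Fix all of
these. It suffices to show that there are $\exp(O(\Lambda^7))$ possible $\id p$.

Let $\Sigma$ consist of $S$, the $2K$ primes and the divisors of $\id{md}_0$. Let
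$V$ be the space of quadratic characters of $G_L$ unramified outside $\Sigma$ and
infinity. It has dimension $O(\Lambda)$ over $\F_2$, and allowing ramification at
$\id p$ adds at most $[L:F]$ to the dimension. So the form of $\Psi_{\id p}$
differs from an element of $\bigwedge^2V$, which we call its \emph{type}, by a
form of rank at most $2[L:F]$. There are $\exp(O(\Lambda^2))$ types.

If $\id p\neq\id p'$ have the same type, the symbol $\Psi_{\id p}\Psi_{\id p'}$
has a form of bounded rank and is ramified at $\id p$. By Lemma~\ref{lem:symbol},
it is a bounded combination of $O(1)$ irreducible characters. Each of them cuts
out a field which has bounded degree and discriminant $X^{O(1)}$, and is ramified
at $\id p$. Apply \eqref{eqn:los} with $\delta=\Lambda^7/\log X$. There are
$\exp(O(\Lambda^7))$ exceptional fields, and we discard the $\exp(O(\Lambda^7))$
primes $\id p$ which ramify in one of them. Since
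$\sqrt{\delta\log Y}\gg\Lambda^{7/2}$, for the remaining ones we get
\[
 \Big|\sum_{\norm\id q\leq Y}\Psi_{\id p}\Psi_{\id p'}(\Fr_{\id q})\Big|\leq\theta^2Y/2 .
\]
Suppose that $N$ primes of one type remain. Sum their symbols with suitable signs,
and apply the Cauchy--Schwarz inequality in $\id q$. This gives
$N^2\theta^2Y\leq NY+N^2\theta^2Y/2$. Hence $N\leq2\theta^{-2}$, which proves the
required bound.
\end{proof}

\section{Main theorem}\label{sect:main}

Call $\id d\in\mathcal D$ \emph{null} if $\lambda^\varepsilon(\id d)=0$ for every
$\varepsilon$.

\begin{prop}\label{prop:density}
Let $\varphi$ be an eigenform. Assume that for every $\id d\in\mathcal D$ and every
finite set of primes there is a non-null $\id d'\in\mathcal D$ such that
$\chi_{\id d}$ and $\chi_{\id d'}$ agree at these primes. Then the number of null
$\id d$ with $\norm\id d\leq X$ is $o(X)$.
\end{prop}

\begin{proof}
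Fix $\epsilon\in(0,1)$, and let $K$ be given by Proposition~\ref{prop:random}.

\emph{Step 1: boxes.} Divide $\mathcal P$ into \emph{blocks}, according to the
position of the norm among the powers of $1+1/(K+1)$. A block is \emph{low} if its
norms lie in $[\exp(\Lambda^3),\exp(\Lambda^4)]$, and \emph{high} if they lie in
$[X^\alpha,X^{1/2}]$. By the upper bound sieve, we can fix $\alpha>0$ so that at
most $\epsilon X$ ideals of norm up to $X$ have no prime factor in a high block.
By the Tur\'an--Kubilius inequality, all but $o(X)$ have at least $K$ prime factors
in low blocks. Only $o(X)$ have two prime factors in the same low or high block.
We discard all these exceptions. We also discard those of
Proposition~\ref{prop:cheb}, with $\mathcal Y$ the set of endpoints of the high
blocks.

For a remaining $\id d\in\mathcal D$, let $P_1,\dots,P_K$ be the first $K$ low
blocks and $P_0$ the first high block which contain a factor of $\id d$. Removing
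these $K+1$ factors leaves an ideal $\id y\in\mathcal D$. Then $\id d$ belongs to
the \emph{box} $\id yP_0P_1\cdots P_K\subseteq\mathcal D$. Every element of a box
gives back the same $\id y$ and the same blocks, so distinct boxes are disjoint.
Their elements have norm at most $3X$. It is therefore enough to prove that a
proportion at most $2\epsilon+o(1)$ of each box is null, uniformly in the box.

Define $\Sigma_0$ from $\id y$ as in Sect.~\ref{sect:cubes}, and split each $P_i$
according to classes in $C_{\Sigma_0}$. There are $\exp(O(\Lambda))$ classes, so
we may ignore the pieces of relative density less than $\exp(-\Lambda^2)$. Replace
each $P_i$ by one of its other pieces. All ideals in $P_0\cdots P_K$ now have the
same class $\kappa$. Apply the hypothesis to an element of the box and to the set
$\Sigma_0$. It gives a non-null ideal $\id{yn}$, with $\id n$ prime to $\Sigma_0$
and of class $\kappa$. So we can choose $\varepsilon$ and $c$ as in
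Sect.~\ref{sect:cubes}.

\emph{Step 2: a random integral cube.} Suppose that an integral cube of dimension
$i-1$ has been chosen. Choose $\id q_{i,0}$ at random in $P_i$. Then choose
$\id q_{i,1}$ at random among the primes of $P_i$ for which $T_{\id q}$ has the
same value in the ring of Proposition~\ref{prop:galois}. Given the previous
choices, each of the two primes is uniformly distributed in $P_i$. By
Lemma~\ref{lem:size} there are $\exp(O(\Lambda^2))$ values of $T_{\id q}$, whereas
$|P_i|\geq\exp(\Lambda^3/2)$. So the two primes coincide with probability $o(1)$.
In that event we declare failure, and choose all later primes independently.
Otherwise Lemma~\ref{lem:extend} gives an integral cube of dimension $i$.

After $K$ steps we have an integral cube with probability $1-o(1)$. For each $x$,
the ideal $\id q_x$ is uniformly distributed in $P_1\cdots P_K$.

\emph{Step 3: the last prime.} Fix such an integral cube, and work modulo $\varpi$
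as in Sect.~\ref{sect:image}. For $\id q\in P_0$ we have
$\bc(\id q)\equiv\mu(\tr\rho(\Fr_{\id q}))$. We claim that this is
$\epsilon$-degenerate for a proportion at most $\epsilon+o(1)$ of the
$\id q\in P_0$.

Let $Z_1\supseteq Z$ be the group of scalars in $\Gamma$. Let $\sigma_1$ represent
a conjugacy class in $\Gal(L/F)$ with $\tr\rb(\sigma_1)\neq0$. It acts on
$\Gamma/Z_1=\id v$ by $\bchi(\sigma_1)\rb(\sigma_1)$, and so it has no nonzero
fixed vector. Hence, for $\sigma$ in a conjugate of $\sigma_1G_L$, the matrix
$\rho(\sigma)$ is conjugate to $\zeta(\sigma)\rho(\sigma_1)$, where
\[
 \zeta(\sigma)=\tr\rho(\sigma)/\tr\rho(\sigma_1)\in Z_1.
\]
If $\psi$ and $\psi'$ are characters of $Z_1$ and $C_\Sigma$, then
$\psi(\zeta(\sigma))\psi'(\sigma)$ is a symbol. Its form is nontrivial exactly
when $\psi$ is nontrivial on $Z$.

Consider the characteristic function of the set of $\sigma$ above this conjugacy
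class which are permitted and make $\mu(\tr\rho(\sigma))$ $\epsilon$-degenerate.
It comes from a function on $Z_1\times C_\Sigma$, whose Fourier expansion has
$\exp(O(\Lambda^2))$ terms. The terms with $\psi$ trivial on $Z$ add up to its
average over $Z$. This average vanishes unless $\sigma$ is permitted, and it is at
most $\epsilon$ by Proposition~\ref{prop:random}. By \eqref{eqn:cheb}, the other
terms contribute at most $Y\exp(O(\Lambda^2)-\Lambda^3)$ when summed over the
range of norms of $P_0$, where $Y$ is the upper endpoint of that range. The primes
of $P_0$ are the permitted primes in this range with
$\tr\rb(\Fr_{\id q})\neq0$, and $|P_0|\geq Y\exp(-2\Lambda^2)$. Summing over
$\sigma_1$ proves the claim.

The vector $\bc(\id q)\in A_K$ is itself a lift of its reduction. So when the
reduction is not $\epsilon$-degenerate, fewer than $\epsilon2^K$ of the ideals
$\id{yq}_x\id q$ are null. Averaging over $\id q$, $x$ and the cube, we find that a
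proportion at most $2\epsilon+o(1)$ of the box is null.
\end{proof}

\begin{thm}\label{thm:main}
Let $g$ satisfy Hypothesis~\ref{Hg}. Let $r=0$ and assume \ref{H0}, or let $r=1$
and assume \ref{H1}. Then the number of quadratic characters $\chi$ with conductor
of norm at most $X$, such that $g\otimes\chi$ has root number $(-1)^r$ and
\[
 \ord_{s=1/2}L(s,g\otimes\chi)>r,
\]
is $o(X)$.
\end{thm}

\begin{proof}
We may fix the components of $\chi$ at infinity and at the primes dividing $2$ and
the level. These determine the root number. More precisely, if $\pi$ is the
representation generated by $g$, the root number of $g\otimes\chi$ is that of $g$
times
\[
 \prod_v\chi_v(-1)\,\epsilon(\tfrac12,\pi_v\otimes\chi_v)/\epsilon(\tfrac12,\pi_v).
\]
The factor at $v$ is $1$ for a principal series and $\chi_v(-1)$ at a real place.
It takes both signs at a prime where $\pi_v$ is square-integrable \cite{w91}. By
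\cite[Theorem~B]{fh}, any family of twists defined by finitely many local
components, with constant root number $(-1)^{i}$ where $i\in\{0,1\}$, contains
twists of order exactly $i$ at the center.

We choose $l\in F^\times$ such that $\chi\chi^l$ is nontrivial at every real place
and $r'=\ord_{s=1/2}L(s,g\otimes\chi^l)$ satisfies $r+r'\leq1$. When $r+r'=1$ we
also ask that $\chi\chi^l$ be nontrivial at a prime above $2$. This is possible,
because changing all the real components multiplies the root number by
$(-1)^{[F:\Q]}$:
\begin{itemize}
\item If $r=0$, and $[F:\Q]$ is even or $g$ is square-integrable at some prime, we
can take $r'=0$.
\item In the remaining case of \ref{H0} we have $\mathbf k=\mathbf 0$, and we take
$r'=1$. The components above $2$ can be changed freely.
\item Under \ref{H1} we take $r'=0$. We change a component above $2$, and either
adjust the sign at an odd square-integrable prime or use that $[F:\Q]$ is odd.
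\end{itemize}

Replace $g$ by $g\otimes\chi^l$ and $\chi$ by $\chi\chi^l$. This does not change
$\rb$. For a suitable $S$, the characters $\chi$ now fall into finitely many
families $\{\chi_{\id d}:\id d\in\mathcal D\}$. Apply
Proposition~\ref{prop:central} to one of them, with $j=r+r'$. It gives an
eigenform for which $\id d$ is null exactly when $L(s,g\otimes\chi_{\id d})$ has
order greater than $r$. The hypothesis of Proposition~\ref{prop:density} holds by
\cite[Theorem~B]{fh}, and the theorem follows.
\end{proof}

The number of quadratic characters with finitely many prescribed components and
conductor of norm at most $X$ is asymptotic to a positive multiple of $X$. The
constant does not depend on the signs at the real places. So each root number
occurs with density $1/2$, and we obtain the following.

\begin{coro}\label{coro:goldfeld}
Assume \ref{Hg} and \ref{H1}. Then $L(s,g\otimes\chi)$ has order $0$ at the center
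for a set of $\chi$ of natural density $1/2$, and order $1$ for a set of natural
density $1/2$. In particular this holds for every modular elliptic curve over $F$
whose $2$-division field has Galois group $S_3$ and which has potentially
multiplicative reduction at some odd prime.
\end{coro}

\begin{coro}\label{coro:theta}
Let $g$, $l$, $u$ and the form $f^{l,u}$ of weight $\mathbf{3/2+k}$ be as in the
main theorem of \cite{st2}. Assume \ref{Hg} and that
$L(1/2,g\otimes\chi^l)\neq0$. Consider the square classes $D$ which are permitted
in the sense of \cite{st2} and have conductor prime to that of $\chi^l$. For
$100\%$ of them, the Fourier coefficient of $f^{l,u}$ at the fundamental
discriminant attached to $D$ is nonzero.
\end{coro}

\begin{proof}
In that setting $g$ transfers to a totally definite quaternion algebra, so
\ref{H0} holds. The $D$ in question have positive density, and each
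$g\otimes\chi^D$ has root number $+1$. By \cite{st2}, the square of the absolute
value of the coefficient is a nonzero multiple of
$L(1/2,g\otimes\chi^l)L(1/2,g\otimes\chi^D)$.
\end{proof}

\section*{Epilogue}

We have not proved Goldfeld's conjecture for every Hilbert newform. The main
restriction is Hypothesis~\ref{Hg}. When every $a_{\id p}$ is divisible by
$\varpi$, as for the forms of level one over $\Q$, the set $\mathcal P$ is empty.
When $\rb$ is merely reducible, we lose the Heisenberg structure behind
Proposition~\ref{prop:image}. For $r=1$ the argument needs Heegner points, so it
says nothing about central derivatives in higher weight. Finally, $K$ grows very
quickly with $1/\epsilon$, and we have not extracted a rate of convergence in
Theorem~\ref{thm:main}.

\end{document}
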